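# Dynamic inference without spatial mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sampling-based inference in a changing graphical model requires random samples that follow the changes. Known algorithms that beat resampling from scratch need strong decay of correlations, such as the Dobrushin–Shlosman condition. We show that such conditions are not needed for a polynomial speedup.

For bounded-degree Markov random fields on $n$ variables whose Gibbs sampler mixes at the optimal rate in relative entropy, we maintain a sample in time $\widetilde O(n^{1-c})$ per update, for a constant $c>0$. This covers models beyond the uniqueness threshold, and under this hypothesis polynomial update time is unavoidable. We then treat a distribution with a global constraint and long-range correlations. In any connected graph with at most $m$ edges, we maintain a **uniformly random spanning tree** under edge insertions and deletions in time $\widetilde O(m^{1-c})$ per update, for an absolute constant $c>0$. Both bounds are expected and amortized, and depend polylogarithmically on the total variation error.

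The algorithms store partial information about a sample. It is enough to make resampling cheap, yet it says almost nothing about the places where the model changes.

## 1 Introduction

Graphical models specify high-dimensional distributions through simple factors, and inference in them is usually carried out by averaging over samples. When the model evolves, for instance during learning, the samples become outdated. Even an optimal static sampler then spends linear time per sample on every update.

Feng, He, Sun and Yin [FHSY21] asked whether inference can instead be performed dynamically. They made Gibbs sampling dynamic, with polylogarithmic cost per sample, under the Dobrushin–Shlosman condition. Their method couples the old and new runs of the chain, and it needs the disagreements to die out.

Static sampling is now understood far beyond that condition. Entropy methods give near-linear time for spin systems outside the uniqueness regime [AJK+22] and for spanning trees [ALO+21], without providing a contractive coupling. This leaves a basic question: *can these samplers also be made dynamic, or is spatial mixing essential?*

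### 1.1 Our results

We give dynamic samplers with polynomially sublinear update time in both settings.

- **Rapidly mixing Markov random fields.** An optimal modified log-Sobolev inequality under all pinnings gives update time $\widetilde O(n^{1-c})$ per sample on bounded-degree graphs. Updates may be non-local, as in [FHSY21]. Under this hypothesis the exponent cannot in general be lowered below $1/2$.
- **Uniform spanning trees.** The update time is $\widetilde O(m^{1-c})$ on arbitrary connected graphs, with no assumption on degrees, expansion or correlations. To our knowledge, no $o(n)$ update time was known even for bounded-degree graphs.

The constants $c$ are small and we have not optimized them. They do not depend on the accuracy.

### 1.2 Related work

Dynamic sampling from graphical models was introduced by Feng, Vishnoi and Yin [FVY19]. Feng, Guo and Yin [FGY22] obtained it from strong spatial mixing on graphs of subexponential growth. Local samplers [AJ22, LWY25, CCLZ26] also support dynamic inference, again in regimes with spatial mixing. All these algorithms are much faster than ours where they apply.

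For spanning trees, single-edge marginals are effective resistances, and these can be approximated dynamically in sublinear time [DGGP19, CGH+20]. Those data structures do not produce a tree. Given suitable overestimates of the marginals, a fresh tree can be drawn in time $\widetilde O(n)$ [ALV22], so our theorem matters most for sparse graphs.

We use several earlier ideas.

- Correcting a sample by a rejection filter appears in [FVY19, FGY22].
- Deriving average-case correlation decay from rapid mixing follows [BKMP05].
- Our noisy observations form a localization scheme in the sense of [CE22].
- Lemma 6.6 is a variant of the domain sparsification of [AD20, ALV22], and its proof adapts the average-case entropy argument of [ALV22].
- Locating edges that carry much electrical energy is a task studied in [GLP21]. Our solution combines sketching [SS11] with the push procedure of [ACL06].

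The main new ingredients are the reduction in Lemma 6.2 and the concentration bound in Lemma 6.5.

### 1.3 Organization of the paper

Section 2 defines the problem, and Section 3 states the results. Section 4 collects preliminaries. Section 5 outlines the algorithm, and Section 6 describes it. The proofs are in Sections 7 and 8, and Section 9 concludes.

## 2 Dynamic inference problem

### 2.1 Markov random fields and spanning trees

A *Markov random field* (MRF) on a graph $(V,E)$ with $n$ vertices is a distribution on $[q]^V$ of the form
$$\mu(x)\propto\exp\Big(\sum_{v\in V}\phi_v(x_v)+\sum_{uv\in E}\phi_{uv}(x_u,x_v)\Big).$$
Degrees are at most $\Delta$ and potentials take values in $[-B,B]\cup\{-\infty\}$, where $q$, $B$ and $\Delta\ge2$ are constants. As in [FHSY21], instances are *permissive*: every assignment to the neighbors of a vertex leaves it a spin of positive weight. An *update* is one of the following:

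- the insertion or deletion of an edge, with its potential;
- a change to the finite values of any number of potentials, with $\sum_a\|\phi'_a-\phi_a\|_\infty\le1$.

In the *spanning tree model*, an instance is a connected unweighted multigraph on a fixed set of $n$ vertices, with at most $m$ edges. The distribution is uniform over its spanning trees. An update inserts or deletes an edge and preserves connectivity.

The *size* $M$ of a model is $n$ for MRFs and $m$ for spanning trees.

### 2.2 Dynamic sampling and inference

A *dynamic sampler with error $\epsilon$* explicitly stores a configuration and reports its changes after each update. At every time, the law of the configuration must be within total variation distance $\epsilon$ of the current distribution. As in [FHSY21], the updates do not depend on the algorithm's randomness, and configurations at different times may be correlated.

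In *dynamic inference* we maintain a statistic of $N\le\mathrm{poly}(M)$ independent such samples. The statistic is *incremental* if it can be updated in time $\widetilde O(d+N)$ when $d$ sample entries change. Empirical marginals are an example.

Throughout, $\widetilde O$ hides factors polynomial in $\log(M/\epsilon)$. Update times exclude the near-linear time needed to read and index the update, which is paid once for all samples.

## 3 Main results

In the continuous-time Gibbs sampler, each free vertex is resampled from its conditional distribution at rate one.

**Condition 3.1 (optimal entropy decay).** There is a constant $\gamma\in(0,1]$ with the following property. Let $\mu'$ be $\mu$ conditioned on any feasible, possibly empty, partial configuration, and let $(P_t)$ be its Gibbs sampler. Then for all $\nu$ and $t\ge0$,
$$\mathrm{KL}(\nu P_t\|\mu')\le e^{-\gamma t}\,\mathrm{KL}(\nu\|\mu').$$

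This is the modified log-Sobolev inequality of optimal order.

**Theorem 3.2 (dynamic sampling from MRFs).** There is $c=c(\Delta,\gamma)>0$ such that, for every $\epsilon\in(0,1)$, MRFs satisfying Condition 3.1 at all times have a dynamic sampler with error $\epsilon$. Its expected preprocessing time is $\widetilde O(n)$, and its expected amortized update time is $\widetilde O(n^{1-c})$.

**Theorem 3.3 (dynamic uniform spanning trees).** There is an absolute constant $c>0$ such that, for every $\epsilon\in(0,1)$, the spanning tree model has a dynamic sampler with error $\epsilon$. Its expected preprocessing time is $\widetilde O(m)$, and its expected amortized update time is $\widetilde O(m^{1-c})$.

**Corollary 3.4 (dynamic inference).** In both models, any incremental statistic of $N$ independent samples can be maintained in expected amortized time $\widetilde O(NM^{1-c})$ per update.

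**Applications on specific models.** Condition 3.1 holds for bounded-degree spin systems that are totally connected, marginally bounded and spectrally independent [CLV21]. It also holds for Ising models
$$\mu(x)\propto\exp(\tfrac12x^\top Jx+h^\top x)\quad\text{with}\quad\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\delta,$$
with $\gamma=\Omega(\delta)$ and arbitrary fields $h$ [AJK+22]. This class includes trees with couplings of order $1/\sqrt\Delta$, whereas uniqueness requires order $1/\Delta$. It also supplies our lower bound.

**Proposition 3.5.** For every $\alpha>0$ there is a class of bounded-degree Ising models satisfying Condition 3.1 on which every dynamic sampler with error $1/n$ needs expected amortized update time $\Omega(n^{1/2-\alpha})$.

## 4 Preliminaries

**Parameters.** Put $\eta=\epsilon/M^{10}$, $\ell=\ln(1/\eta)$ and $k=\lfloor M^c\rfloor$. We assume that $k$ is sufficiently large and that $\ell\le k$. Otherwise $M=\widetilde O(1)$, and static sampling already meets the claimed bounds.

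**Electrical networks.** Let $W$ be a connected graph with positive weights $w_f$. For an edge $f=uv$, let $b_f=\mathbf 1_u-\mathbf 1_v$ and $\nabla_fh=b_f^\top h$. Define
$$L_W=\sum_fw_fb_fb_f^\top,\qquad \mathcal E_W(h)=h^\top L_Wh,\qquad K(e,f)=\sqrt{w_ew_f}\;b_e^\top L_W^+b_f .$$
Let $\mu_W(T)\propto\prod_{f\in T}w_f$ on spanning trees. Write $X_f=\mathbf 1[f\in T]$ and $p_f(W)=\mathbb E X_f$.

We use the following standard facts [LP16]. The matrix $K$ is an orthogonal projection and $K(f,f)=p_f(W)$. Increasing other weights cannot increase $p_f$. The potential $h=w_eL_W^+b_e$ satisfies
$$\max h-\min h=\nabla_eh=p_e\le1,\qquad w_f|\nabla_fh|\le w_e,\qquad \mathcal E_W(h)\le w_e. \tag{1}$$

**Algorithms.** All weights below lie in $[\eta^{O(1)},\eta^{-O(1)}]$.

- Symmetric diagonally dominant systems can be solved to accuracy $\eta^{O(1)}$ in time $\widetilde O(m)$ [ST14]. Random projections then estimate all $p_f$ within a factor of two in time $\widetilde O(m)$, with failure probability $\eta$ [SS11].
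- Consider the walk that adds a uniformly random non-tree edge and then removes an edge $f$ of the resulting cycle with probability proportional to $1/w_f$. With $r$ non-tree edges, it is $\eta^{O(1)}$-close to $\mu_W$ after $\widetilde O(r)$ steps from any start [CGM21]. Each step takes amortized time $\widetilde O(1)$ when the tree is stored in a link-cut structure [ALO+21].

**Concentration.** Let $Z$ be a martingale started at zero, with jumps at most $b$ and predictable quadratic variation at most $v$. Freedman's inequality [Fre75], in its version for jump processes, gives
$$\Pr[\sup|Z|\ge\lambda]\le2\exp\Big(-\frac{\lambda^2}{2v+2b\lambda/3}\Big).$$
Next, let independent positive semidefinite $d\times d$ matrices have norms at most $b$ and expected sum $I$. By the matrix Chernoff bound [Tro12], their sum dominates $I/2$ except with probability $de^{-1/(8b)}$.

## 5 Outlines of algorithm

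Every $k$ steps we draw a static sample and store a *record*, which is partial information about it. The output is always drawn from the current distribution conditioned on the record. This is cheap if the record determines most of the configuration.

An update reweights the law of the record. We first forget the small part of the record that is informative about the update. The reweighting factor is then within $1\pm O(1/k)$ of a constant, with overwhelming probability. A rejection test corrects the remaining bias, and forces a restart only with probability $O(1/k)$. The threshold for the test comes from an independent second record.

For MRFs, the record is the configuration outside balls of radius $O(\log k)$ around the updates.

For spanning trees, revealing even distant edges can give too much away. Take a long path of doubled edges, closed into a cycle by an edge $e$. Seeing one doubled edge with both copies absent proves that $e$ is in the tree. We therefore record *noisy* observations of the edges, and prove three facts.

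1. If each observed edge carries little of the electrical energy of $e$, the observations barely change the marginal of $e$. This holds even when they carry nearly all the energy together.
2. The other edges lie in a small set that can be found quickly.
3. Given the observations, most edges are almost determined, and the tree can be resampled in sublinear time.

## 6 Dynamic sampling by screening

### 6.1 Screening schemes

We split updates into *steps* and group the steps into *phases* of length $k$. Let $\mu_0,\dots,\mu_k$ be the distributions in a phase. For a constant $C\ge2$, each step $i$ has one of two types.

- It is *silent*, and $d_{\rm TV}(\mu_{i-1},\mu_i)\le\eta$.
- It is *tested*, and comes with a function $\rho_i$ from configurations to $[1/C,C]$. Given a stored configuration $x$, a coin of bias $\rho_i(x)/C$ can be tossed in expected time $\widetilde O(1)$.

Put $\bar\rho_i=\mathbb E_{\mu_{i-1}}\rho_i$, $\zeta=1/(2Ck)$ and $N_0=\lceil C^2\zeta^{-2}\ell\rceil=\widetilde O(k^2)$.

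**Definition 6.1 (screening scheme).** For each start time $a$, a screening scheme gives a random map from a configuration $X$ to records $Y_a,\dots,Y_k$, where $Y_{j+1}$ is a function of $Y_j$. The map may depend on auxiliary randomness independent of $X$, which we regard as fixed. Let $\pi_i^j$ be the law of $Y_j$ when $X\sim\mu_i$. For tested steps $i$ with $a<i\le j$, put
$$r_i^j(y)=\mathbb E_{\mu_{i-1}}[\rho_i(X)\mid Y_j=y].$$
We require the following.

- **(reweighting)** $\pi_i^j(y)=\pi_{i-1}^j(y)\,r_i^j(y)/\bar\rho_i$.
- **(screening)** $\pi_{i-1}^j\big(|r_i^j-\bar\rho_i|>\zeta\big)\le\eta$.
- **(efficiency)** There is an online data structure, called a *copy*, that starts by drawing $Y_a\sim\pi_a^a$. At time $j$ it can redraw its stored configuration, first from $\mu_{j-1}(\cdot\mid Y_j)$ if $j>a$, and then from $\mu_j(\cdot\mid Y_j)$. Except with probability $O(\eta)$ each, the initialization and the draws can be coupled to exact ones, with the draws independent given the record. With at most $N_0+1$ draws per step, its expected total time is $\widetilde O(M)$.

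**Algorithm 1 (one phase).** Start two independent copies at time $0$, the *main* copy and the *reference* copy. At each step $j=1,\dots,k$:

1. Replace the record $Y_{j-1}$ by $Y_j$ in both copies.
2. If the step is tested, each copy draws $N_0$ configurations from $\mu_{j-1}(\cdot\mid Y_j)$, tosses the coin for each, and multiplies the average by $C$. Call the results $\hat\rho$ (main) and $\rho^*$ (reference). With probability $\min\{1,\hat\rho/(\rho^*+4\zeta)\}$, keep the main copy. Otherwise replace it by a fresh copy started at time $j$.
3. Let the main copy draw from $\mu_j(\cdot\mid Y_j)$, and output its configuration.

**Lemma 6.2.** Given a screening scheme, the output of Algorithm 1 at each time $j$ is $\epsilon$-close to $\mu_j$. A phase takes expected time $\widetilde O(M)$.

### 6.2 A scheme for Markov random fields

Each update is one tested step.

For an update of the edge $uv$, consider the product of the factors meeting $\{u,v\}$, summed over the spins of $u$ and $v$. Call it $Z(x)$ before the update and $Z'(x)$ after it. Set $\rho=Z'/Z$ and *mark* $u$ and $v$. By permissiveness, $\rho\in[1/C,C]$ for a constant $C\ge3$.

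For a potential update, put $g_a=\phi'_a-\phi_a$, with value zero at infinite entries. Set $\rho=\exp(\sum_ag_a)$. Call a term *large* if $\|g_a\|_\infty\ge k^{-8}$, and mark the vertices of the large terms.

To toss the coin for this $\rho$, run $\mathrm{Poisson}(2\|g_a\|_\infty)$ trials for each $a$, which is at most two trials in total on average. Each succeeds with probability $\frac12(1-g_a(x)/\|g_a\|_\infty)$. No trial succeeds with probability $\rho(x)\exp(-\sum_a\|g_a\|_\infty)$, and independent thinning turns this into $\rho(x)/C$.

Let $t_0=(5/\gamma)\ln k$ and $r_0=\lceil e^2\Delta t_0\rceil$. For a copy started at time $a$, let $R_j$ consist of the vertices within distance $r_0$ of those marked in steps $a+1,\dots,j$. Every changed edge has marked ends, so this set is the same in all graphs from time $a$ to time $j$. The record is $Y_j=X_{V\setminus R_j}$.

**Lemma 6.3.** Under Condition 3.1, this is a screening scheme if $c=c(\Delta,\gamma)$ is small enough.

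### 6.3 A scheme for spanning trees

We first state the three facts from Section 5 precisely, beginning with the one about locating edges.

**Lemma 6.4 (locating large gradients).** Let $Q\ge2$, and let $W$ be connected, with at most $m$ edges and weights in $[1/Q,Q]$, where $Q\le m$. In time $\widetilde O(m)$ one can compute an edge set $F_0$. For any vertex $v$, one can compute an edge set $F_v$ in time $Q^{O(1)}$. With probability at least $1-\eta$, we have $|F_0|\le m/Q$ and the following holds.

Whenever $\mathcal E_W(h)\le Q$, $\|L_Wh\|_1\le Q$, and $L_Wh$ is supported on $S$, every edge $f$ of $W$ outside $F_0\cup\bigcup_{v\in S}F_v$ satisfies $|\nabla_fh|\le1/Q$.

Fix an integer $t$. To *observe* an edge $f$ of the graph, draw $\min\{t,\mathrm{Poisson}(t)\}$ independent signs $\delta\in\{\pm\frac12\}$, each taking the value $\delta$ with probability
$$\tfrac12(1+\delta X_f)=\tfrac12(1+\delta)^{X_f}.$$
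If $T\sim\mu_W$, its law given the observations is $\mu_{W'}$. Here the *posterior graph* $W'$ is obtained by multiplying each observed weight by $\prod(1+\delta)\in[2^{-t},2^t]$.

**Lemma 6.5 (screening).** Let $t$ be sufficiently large and $\theta=e^{-300t}$. Let $e$ be an edge of $W$, and let $O$ be a set of other edges with $K(e,f)^2\le\theta^2$ for all $f\in O$. Draw $T\sim\mu_W$ and observe all edges of $O$. Then
$$\Pr\big[\,|p_e(W')-p_e(W)|>2\theta^{1/4}\,\big]\le\exp(-e^t).$$

Next, fix an edge set $\mathcal C$, called the *core*, and a rate $s\in[1/m,1)$. A *round* transforms a tree $T$ as follows. Form the subgraph consisting of $\mathcal C\cup T$ and each other edge independently with probability $s$. Divide the weights of all its non-core edges by $s$. Draw the next tree from the spanning tree distribution of this weighted subgraph.

**Lemma 6.6 (resampling).** Let $\tau=s/(10^7\ell)$. If $p_f(W)\le3\tau$ for all $f\notin\mathcal C$, then $\widetilde O(s^{-1/4})$ rounds from any tree give a tree that is $\eta$-close to $\mu_W$.

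**Steps.** Let $b=\lceil2\log_2(1/\eta)\rceil$. To insert $e$, give it weight $2^{-b}$ in a silent step, and then double its weight in $b$ tested steps with $\rho=2^{X_e}$. A deletion reverses this, with $\rho=2^{-X_e}$. The silent step changes the distribution by $p_e\le n2^{-b}\le\eta$. Thus $C=2$, and an update consists of $O(\ell)$ steps.

**Records.** Set
$$t=\lceil600\ln k\rceil,\qquad\theta=e^{-300t},\qquad Q_1=\theta^{-2},\qquad s=k^{-12}.$$
For a copy started at time $a$, let $G$ be the current graph with all its weights set to one. Apply Lemma 6.4 to $G$ with parameter $Q_1$.

Let $U_j$ consist of the edges touched in steps $a+1,\dots,j$, together with the edge of fractional weight at time $a$, if there is one. Thus $|U_j|\le k+1$. Define
$$R_j=U_j\cup F_0\cup\bigcup_{v\text{ an end of an edge in }U_j}F_v .$$
The record $Y_a$ consists of observations of all edges in $E(G)\setminus R_a$. The record $Y_j$ keeps those of the edges outside $R_j$.

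**Lemma 6.7.** This is a screening scheme if $c$ is a small enough absolute constant.

## 7 Proofs for dynamic sampling

### 7.1 Analysis of the rejection test (proof of Lemma 6.2)

A phase has $O(k^5)$ initializations and draws. We may assume that all of them are exact, at a cost of $O(k^5\eta)$ in total variation.

**The reference copy.** Fix a tested step $j$. The reference record has law $\pi_0^j$. Put $\lambda_i=(1-C\zeta)^{-i}\le2$. For $i<j$ we construct measures $\sigma_i\le\pi_0^j$, of mass at least $1-2i\eta$, such that $\sigma_i\le\lambda_i\pi_i^j$. Start with $\sigma_0=\pi_0^j$.

If step $i$ is silent, take $\sigma_i=\min\{\sigma_{i-1},\lambda_{i-1}\pi_i^j\}$. This loses mass at most $2\eta$.

If step $i$ is tested, remove the records with $|r_i^j-\bar\rho_i|>\zeta$. By screening, this loses mass at most $2\eta$. By reweighting, $\pi_i^j\ge(1-C\zeta)\pi_{i-1}^j$ on the remaining records.

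Applying screening once more gives $\pi_0^j(|r_j^j-\bar\rho_j|>\zeta)\le2k\eta$. By Hoeffding's inequality, the thresholds $z_j=\rho^*+4\zeta$ satisfy
$$\bar\rho_j+2\zeta\le z_j\le\bar\rho_j+6\zeta \tag{2}$$
at all tested steps, except with probability $O(k^2\eta)$. Fix a run of the reference copy that satisfies (2). This run does not depend on the main copy.

**The main copy.** Call a law of the main copy *correct at time $j$* if its record has law $\pi_j^j$, conditionally on its start time and auxiliary randomness. Mixtures of correct laws are correct, and a correct law yields an output with law $\mu_j$.

Suppose the law is correct at time $j-1$. After line 1 the record has law $\pi_{j-1}^j$. For a silent step, this is within $\eta$ of a correct law.

For a tested step, the estimate $\hat\rho$ is unbiased for $r_j^j(y)$, so
$$\pi_{j-1}^j(y)\,\mathbb E[\hat\rho/z_j\mid y]=(\bar\rho_j/z_j)\,\pi_j^j(y).$$
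The measure of kept records is at most this pointwise. By screening, Hoeffding's inequality and (2), the missing mass is
$$\mathbb E(\hat\rho/z_j-1)_+\le C^2\Pr[\hat\rho>\bar\rho_j+2\zeta]\le2C^2\eta .$$
Rejected copies are replaced by correct ones. So each step maps a correct law to within $O(\eta)$ of a correct law. Errors add, and the total error is $O(k^5\eta)\le\epsilon$.

The same computation bounds the rejection probability at each step by $6C\zeta+O(k^5\eta)=O(1/k)$. So a phase starts $O(1)$ copies in expectation. Each uses fresh randomness, and would cost $\widetilde O(M)$ in expectation even if it were kept to the end of the phase. ∎

### 7.2 Analysis for Markov random fields (proof of Lemma 6.3)

**Reweighting.** For a potential update, $\mu_i\propto\mu_{i-1}\rho_i$. For an update of the edge $uv$, the same identity holds for the marginals on $V\setminus\{u,v\}$, and $u,v\in R_j$. Summing over the unrecorded spins gives the claim.

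**Efficiency.** We have $|R_j|\le2k^9\Delta^{r_0+1}=k^{O(\Delta\log\Delta/\gamma)}$. By permissiveness, a feasible configuration can be built greedily, and it can be repaired at $u,v$ after an edge update.

A feasible configuration has relative entropy $O(n)$ with respect to any conditional distribution consistent with it. By Condition 3.1, running the Gibbs sampler for time $O(\ell/\gamma)$ therefore gives error $\eta$. The initialization costs $\widetilde O(n)$. Each of the $\widetilde O(k^3)$ draws runs only on $R_j$ and costs $\widetilde O(|R_j|)$. For small $c$ the total is $\widetilde O(n)$.

**Screening.** Write $\mu=\mu_{i-1}$ and $\rho=\rho_i$. Suppose that screening fails. Then one of the two events $\pm(r_i^j(Y_j)-\bar\rho_i)>\zeta$ has probability at least $\eta/2\ge e^{-2k}$. Let $\nu$ be $\mu$ conditioned on that event, so that
$$\mathrm{KL}(\nu\|\mu)\le2k,\qquad|\mathbb E_\nu\rho-\mathbb E_\mu\rho|>\zeta. \tag{3}$$

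We first replace $\rho$ by a function $\rho^\circ$ of few spins. For an edge update take $\rho^\circ=\rho$. For a potential update, let $g$ be the sum of the terms that are not large, and put $\rho^\circ=\rho\,e^{\mathbb E_\mu g-g}$.

Changing spin $v$ changes $g$ by at most some $d_v$, where $\max_v d_v=O(k^{-8})$ and $\sum_vd_v\le4$. By Herbst's argument for the modified log-Sobolev inequality [BT06], $g$ is subgaussian under $\mu$, with variance proxy $O(\sum_v d_v^2)=O(k^{-8})$. The variational formula for relative entropy and (3) give $\mathbb E_\nu|g-\mathbb E_\mu g|=O(k^{-3})$. Thus $\mathbb E|\rho-\rho^\circ|=O(k^{-3})$ under both $\mu$ and $\nu$.

The function $\rho^\circ$ is bounded and depends on $O(k^8)$ vertices, each within distance one of a marked vertex. Start two Gibbs samplers from the same sample of $\nu$, with the same clocks and random choices. The first updates all vertices. The second updates only $R_j$, so it preserves $\nu$.

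At time $t_0$ they can give different values of $\rho^\circ$ only if a disagreement has travelled in from outside $R_j$. This requires a path of $r_0$ distinct vertices, ending at a vertex read by $\rho^\circ$, whose clocks ring in order. The probability is at most
$$O(k^8)\,(\Delta t_0)^{r_0}/r_0!\le O(k^8)\,e^{-r_0}=O(k^{-2}).$$
By Condition 3.1 and Pinsker's inequality, $d_{\rm TV}(\nu P_{t_0},\mu)\le(ke^{-\gamma t_0})^{1/2}=k^{-2}$. Together these bounds give $|\mathbb E_\nu\rho-\mathbb E_\mu\rho|=O(k^{-2})$, contradicting (3). ∎

### 7.3 Analysis for spanning trees

#### Locating large gradients (proof of Lemma 6.4)

Let $L=L_W$, and let $D=\mathrm{diag}(d_v)$ hold the weighted degrees. Put
$$r=\lceil48Q^5\rceil,\qquad\sigma=\frac1{2Q^2r^3},\qquad L_\sigma=L+\sigma D,\qquad A=\sigma L_\sigma^{-1}D .$$
Then $h=Ah+L_\sigma^{-1}Lh$. We bound the gradient of each term by $1/(2Q)$.

**The first term.** Since $A\mathbf 1=\mathbf 1$, Cauchy–Schwarz gives
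$$w_f(\nabla_fAh)^2\le\kappa_f\,\mathcal E_W(h),\qquad\text{where }\kappa_f=w_f\,b_f^\top AL^+A^\top b_f .$$
If $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$ are the eigenvalues of $D^{-1}L$, then
$$\sum_f\kappa_f=\sum_{i\ge2}\Big(\frac{\sigma}{\lambda_i+\sigma}\Big)^2 .$$

Double every edge and take an Euler tour, which visits each vertex $v$ exactly $\deg(v)$ times. Cut it into at most $\lceil2m/r\rceil$ segments of at most $r$ positions. If $x$ vanishes at the first vertex of every segment, Cauchy–Schwarz along the segments gives $x^\top Dx\le2Q^2r^2\,x^\top Lx$.

So at most $\lceil2m/r\rceil$ eigenvalues, including $\lambda_1$, are below $1/(2Q^2r^2)=r\sigma$. Consequently
$$\sum_f\kappa_f\le\frac{2m}r+\frac m{r^2}\le\frac{3m}r .$$

We have $\kappa_f=w_f\,\mathcal E_W(L^+A^\top b_f)$, the squared norm of a linear image of $b_f$. As in [SS11], $O(\ell)$ random projections estimate all $\kappa_f$ within a factor of two, up to a negligible additive error. Each projection needs one solve in $L$ and one in $L_\sigma$.

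Let $F_0$ be the set of edges with estimate at least $1/(8Q^4)$. Then $|F_0|\le16Q^4\cdot3m/r\le m/Q$. Every other edge has $\kappa_f\le1/(4Q^4)$, and hence $|\nabla_fAh|\le1/(2Q)$.

**The second term.** Put $\alpha=1/(2Q^2)$. Starting from $x=0$, maintain the residual $y=\mathbf 1_v-L_\sigma x$. While some vertex $u$ has $y_u>\sigma\alpha d_u$, *push* it by adding $y_u/((1+\sigma)d_u)$ to $x_u$.

A push takes time $O(\deg u)$ and keeps $y\ge0$. It lowers $\|y\|_1$ by $\sigma y_u/(1+\sigma)\ge\sigma^2\alpha\deg(u)/(2Q)$. So the total time is $Q^{O(1)}$. Let $F_v$ be the set of edges incident to pushed vertices.

At the end, $0\le y\le\alpha L_\sigma\mathbf 1$. Since $L_\sigma^{-1}$ is entrywise nonnegative, $0\le L_\sigma^{-1}\mathbf 1_v-x\le\alpha\mathbf 1$. Thus $|\nabla_fL_\sigma^{-1}\mathbf 1_v|\le\alpha$ for $f\notin F_v$. Summing over $v\in S$ gives $|\nabla_fL_\sigma^{-1}Lh|\le\alpha Q=1/(2Q)$. ∎

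#### Concentration of the posterior marginal (proof of Lemma 6.5)

Give each edge of $O$ a rate-one Poisson clock on $[0,t]$. Its first $t$ rings carry its signs, and later rings are ignored. We reveal the signs in time order, with one exception described below. Let $K$ and $p$ refer to the posterior graph given the signs revealed so far, and put
$$\varphi_f=K(e,f),\qquad\Psi=\sum_{f\in O}\varphi_f^4 .$$
Initially $\Psi\le\theta^2\sum_f\varphi_f^2\le\theta^2$. If $f$ rings while $\varphi_f^2>\theta$, we *postpone* its sign until the end. We stop the process if $\Psi$ exceeds $\theta^{3/2}$.

**One revealed sign.** Given the past, a sign at $f$ equals $\delta$ with probability $(1+\delta p_f)/2$. Hence $\xi=\delta/(1+\delta p_f)$ has mean zero, and $|\xi|\le1$. The Sherman–Morrison formula gives
$$p_e'=p_e-\xi\varphi_f^2,\qquad\varphi_g'=\varphi_g-\xi\varphi_fK(f,g)\quad(g\ne f),\qquad\varphi_f'=\frac{\sqrt{1+\delta}}{1+\delta p_f}\,\varphi_f .$$
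In particular $|\varphi_f'^4-\varphi_f^4|\le3\varphi_f^4$. For real $x,d$ we have
$$0\le(x+d)^4-x^4-4x^3d\le8x^2d^2+3d^4 .$$
Therefore $|\Psi'-\Psi+4\xi\varphi_fu_f|\le v_f$, where
$$u_f=\sum_{g\in O\setminus\{f\}}K(f,g)\varphi_g^3,\qquad v_f=8\varphi_f^2\sum_{g\in O}K(f,g)^2\varphi_g^2+6\varphi_f^4 .$$

The symmetric matrix $(K(f,g)^2)$ has row sums at most one, so $\sum_fv_f\le14\Psi$. Also $\|K-\mathrm{diag}K\|\le1$, so before stopping
$$\sum_fu_f^2\le\sum_{g\in O}\varphi_g^6\le\Psi^{3/2}\le\theta^{9/4}.$$
For a sign that is not postponed, we further have $v_f\le8\theta\Psi^{1/2}+6\theta^2\le14\theta^{7/4}$.

**The process does not stop.** By these estimates, $\Psi$ has drift at most $14\Psi$ and jumps at most $18\theta^{13/8}$. Its predictable quadratic variation grows at rate at most
$$32\,\theta\cdot\theta^{9/4}+2\cdot14\theta^{7/4}\cdot14\theta^{3/2}=424\,\theta^{13/4}.$$
By Freedman's inequality, its martingale part stays below $\theta^{25/16}$, except with probability $2\exp(-\theta^{-1/16}/13)$. In that case Grönwall's inequality gives, up to and including the stopping time,
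$$\Psi\le(\theta^2+\theta^{25/16})\,e^{14t}<\theta^{3/2}.$$
So the process runs to time $t$.

**The revealed signs.** The stopped process $p_e$ is a martingale, with jumps at most $\theta$ and predictable quadratic variation at most $t\theta^{3/2}$. It moves by at most $\theta^{1/4}$, except with probability $2\exp(-\theta^{-1/2})$.

**The postponed signs.** Before stopping, signs are postponed at rate at most $\Psi/\theta^2\le\theta^{-1/2}$. Let $\mathcal P$ be the set of edges with postponed signs. By a Poisson tail bound, $|\mathcal P|\le2t\theta^{-1/2}$, except with probability $\exp(-t\theta^{-1/2}/3)$. At time $t$, Cauchy–Schwarz then gives
$$\sum_{f\in\mathcal P}\varphi_f^2\le\sqrt{|\mathcal P|\,\Psi}\le\sqrt{2t\theta}.$$

Revealing these signs multiplies the weights on $\mathcal P$ by factors in $[2^{-t},2^t]$. The resistance $p_e/w_e$ is both the minimum energy of a unit flow between the ends of $e$ and the maximum of $2\nabla_eh-\mathcal E(h)$. The old optimizers of these two problems have energy $\varphi_f^2/w_e$ on edge $f$. Substituting them into the new problems shows that $p_e$ changes by at most
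$$2^t\sum_{f\in\mathcal P}\varphi_f^2\le2^t\sqrt{2t\theta}\le\theta^{1/4}.$$
The three failure probabilities sum to less than $\exp(-e^t)$. ∎

#### Convergence of the rounds (proof of Lemma 6.6)

Let $\psi(x,p)=x\ln(x/p)-x+p\ge0$. We need two inequalities.

First, consider any weighted spanning tree distribution $\mu$, with marginals $p_f$. The matrix-tree theorem and the bound $\ln\det Z\le\mathrm{tr}(Z-I)$ give
$$\ln\mathbb E_\mu\prod_fz_f^{X_f}\le\sum_fp_f(z_f-1).$$
Let $\nu\ll\mu$ have marginals $x_f$. Taking $z_f=x_f/p_f$ in the variational formula for relative entropy yields
$$\sum_f\psi(x_f,p_f)\le\mathrm{KL}(\nu\|\mu). \tag{4}$$

Second, for $p\le10^{-6}$ and $x\in[0,1]$,
$$\psi(1-x,1-p)\le2(x-p)^2\le\tfrac14\psi(x,p). \tag{5}$$
The left inequality follows from $\ln y\le y-1$. For the right one, if $x\le1/16$, use $\psi(x,p)\ge(x-p)^2/(2\max\{x,p\})$. Otherwise use $\psi(x,p)\ge x(\ln\frac1{16p}-1)\ge8x$.

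**One round.** Give each non-core edge an independent exponential clock of rate one. When it rings, erase the edge unless it belongs to $T$. Let $H_u$ be the graph remaining at time $u$, with non-core weights multiplied by $e^u$.

If $T\sim\mu_W$, then its posterior law at time $u$ is $\mu_{H_u}$. A round runs this process to time $u_*=\ln(1/s)$ and draws from $\mu_{H_{u_*}}$. In particular, it preserves $\mu_W$.

Now let $T\sim\nu$, and let $\nu_u$ be its posterior law, with marginals $x_f$. Let $I(u)$ be the relative entropy between the laws of the erasure history up to time $u$ under $\nu$ and under $\mu_W$. The chain rule gives
$$\mathrm{KL}(\nu\|\mu_W)-I(u)=\mathbb E\,\mathrm{KL}(\nu_u\|\mu_{H_u}).$$
A surviving non-core edge is erased with intensity $1-x_f$ under the first law and $1-p_f(H_u)$ under the second. The relative entropy formula for jump processes gives
$$I'(u)=\mathbb E\sum_{f\in H_u\setminus\mathcal C}\psi\big(1-x_f,\,1-p_f(H_u)\big).$$

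Whatever $T$ is, $H_u$ contains the core and the edges whose clocks have not rung. These edges have expected Laplacian $L_W$. After normalization by $L_W$, each random summand has norm at most $3\tau/s$. The deterministic core terms can be split into equally small pieces.

By the matrix Chernoff bound, $L_{H_u}\succeq L_W/2$ except with probability $\eta^{10}$. In that case all non-core edges have $p_f(H_u)\le6\tau/s\le10^{-6}$, so (4) and (5) apply. In the exceptional case the sum is $O(m^2\ell)$, because every tree has probability $e^{-O(m\ell)}$ and bridges contribute zero. Hence
$$I'(u)\le\tfrac14\big(\mathrm{KL}(\nu\|\mu_W)-I(u)\big)+\eta^8 .$$

Integrate this inequality and apply data processing. The law $\nu'$ after one round satisfies
$$\mathrm{KL}(\nu'\|\mu_W)\le I(u_*)\le(1-s^{1/4})\,\mathrm{KL}(\nu\|\mu_W)+u_*\eta^8 .$$
The initial relative entropy is $O(m\ell)$. After $O(s^{-1/4}\ell)$ rounds it is at most $\eta^2$, and Pinsker's inequality finishes the proof. ∎

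#### Implementation of the scheme (proof of Lemma 6.7)

All exponents written $O(1)$ here are absolute. We choose $c$ so that every quantity $k^{O(1)}$ below is at most $\sqrt m$. The randomized preprocessing fails with probability $O(\eta)$, which Definition 6.1 allows and which adds negligibly to the expected time.

**Reweighting.** At a tested step $\mu_i\propto\mu_{i-1}\rho_i$, and the observations are generated from the tree by the same rule under both laws. The identity follows from Bayes' rule.

**Screening.** Let the tested step $i\le j$ act on $e$, and let $G'$ be the weighted graph of $\mu_{i-1}$. Put $h=w_eL_{G'}^+b_e$. The graphs $G$ and $G'$ differ only on $U_j$, by at most one in each weight. So
$$L_Gh=w_eb_e+(L_G-L_{G'})h$$
is supported on the ends of edges in $U_j$. By (1), $\|L_Gh\|_1\le2k+4$ and $\mathcal E_G(h)\le k+2$.

Every recorded edge $f$ has weight one. Lemma 6.4 and (1) give
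$$K_{G'}(e,f)^2=(\nabla_fh)^2/w_e\le|\nabla_fh|\le1/Q_1=\theta^2 .$$
Thus Lemma 6.5 applies. The conditional mean of $\rho_i$ is $1+p_e$ or $1-p_e/2$, evaluated in the posterior graph. Screening follows, since $2\theta^{1/4}\le\zeta$ and $\exp(-e^t)\le\eta$.

**Efficiency: the core.** To initialize, draw a tree $T$, store it in a link-cut structure, and generate its record. Let $W_0$ be $G$ reweighted by this record. Estimate all $p_f(W_0)$ within a factor of two, and let $\mathcal C_0$ be the set of edges with estimate at least $\tau$. This takes time $\widetilde O(m)$.

Every posterior graph $W$ needed at time $j$ agrees with $W_0$ outside $U_j\cup(R_j\setminus F_0)$. This set has at most $k_1=k^{O(1)}$ edges, and their weights differ by at most $Q_1$.

Apply Lemma 6.4 a second time, to $W_0$ with parameter $Q_2=6k_1Q_1$, obtaining sets $F_0'$ and $F_v'$. The core $\mathcal C$ at time $j$ consists of $\mathcal C_0$, $F'_0$, the edges of $U_j\cup(R_j\setminus F_0)$, and the sets $F'_v$ for their ends. It gains only $k^{O(1)}$ edges after initialization, and maintaining it takes time $\widetilde O(k^{O(1)})$.

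Let $f\notin\mathcal C$. Put $h=w_fL_W^+b_f$ and $h_0=w_fL_{W_0}^+b_f$. Then $L_{W_0}(h-h_0)=(L_{W_0}-L_W)h$ is supported on the ends of the changed edges. By (1),
$$\|L_{W_0}(h-h_0)\|_1\le2k_1Q_1,\qquad\mathcal E_{W_0}(h-h_0)\le2(Q_1+k_1Q_1)+2Q_1\le Q_2 .$$
Lemma 6.4 gives
$$p_f(W)=p_f(W_0)+\nabla_f(h-h_0)\le2\tau+1/Q_2\le3\tau .$$
By Lemma 6.6, each draw can be made with $\widetilde O(s^{-1/4})=\widetilde O(k^3)$ rounds, starting from the stored tree. A copy makes $\widetilde O(k^3)$ draws, and therefore $\widetilde O(k^6)$ rounds.

**Efficiency: the cost of a round.** A round is implemented with the walk of Section 4. Its expected time is $\widetilde O(|\mathcal C\setminus T|+sm)$, where the sampled edges are generated by geometric skipping.

We first bound $|\mathcal C\setminus T|$ at initialization. Given $d$ signs at an edge, guess that it is in the tree if at least $5d/8$ of them are positive. By Hoeffding's inequality, the guess is wrong with probability at most $e^{-d/32}$. Averaging over $d=\min\{t,\mathrm{Poisson}(t)\}$ gives at most $2e^{-t/33}\le2k^{-18}$.

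So the posterior marginal $p_f$ of an observed edge satisfies $\mathbb E\,p_f(1-p_f)\le2k^{-18}$. Every edge of $\mathcal C_0$, except possibly one of fractional weight, has $p_f\ge p_f(W_0)\ge\tau/2$. Given the record, $T$ has the posterior law. Therefore
$$\mathbb E|\mathcal C_0\setminus T|\le1+\frac2\tau\,\mathbb E\sum_fp_f(1-p_f)\le1+\frac2\tau\big(2mk^{-18}+|R_a|\big)=\widetilde O(m/k^6).$$
Here we used $|R_a|\le m/Q_1+k^{O(1)}$. The rest of the core has at most $m/Q_2+k^{O(1)}$ edges.

All spanning trees of a subgraph omit the same number of its edges. So a round increases $|\mathcal C\setminus T|$ by at most the number of sampled edges, whose mean is at most $sm$. Over $\widetilde O(k^6)$ rounds this adds $\widetilde O(m/k^6)$. Every round therefore takes expected time $\widetilde O(m/k^6)$, and the total is $\widetilde O(m)$.

Finally, a silent deletion may remove an edge of the stored tree. That edge had weight at most $2^{1-b}$ at the last draw, so this has probability at most $n2^t2^{1-b}+O(\eta)=O(\eta)$. We then restart the rounds from an arbitrary spanning tree, which adds negligibly to the expected time. ∎

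## 8 Proofs for dynamic inference

### 8.1 Proofs of the main theorems

By Lemmas 6.3 and 6.7, both models have screening schemes. By Lemma 6.2, each output has error at most $\epsilon$, and $k$ steps take expected time $\widetilde O(M)$. Each phase starts afresh, so errors do not accumulate between phases.

An update consists of $O(\ell)$ steps. Charging the first phase to preprocessing gives expected amortized update time $\widetilde O(M/k)=\widetilde O(M^{1-c})$. This proves Theorems 3.2 and 3.3.

For Corollary 3.4, run $N$ independent samplers. The number of changed entries is at most their total running time, so the statistic is updated within the same bound. ∎

### 8.2 Proof of the lower bound

Take the complete $d$-ary tree of depth $H$, with Ising coupling $\beta=1/(8\sqrt d)$. Its adjacency eigenvalues lie in $[-2\sqrt d,2\sqrt d]$. So $\lambda_{\max}(J)-\lambda_{\min}(J)\le1/2$, and Condition 3.1 holds for all fields.

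Let the field at the root alternate between $0$ and $1/2$, with all other fields zero. The expected sum of the leaf spins alternates between $0$ and
$$\tanh(1/2)\,(d\tanh\beta)^H\ge\tanh(1/2)\,(\sqrt d/9)^H .$$
Since $n\le2d^H$, this is $\Omega(n^{1/2-\alpha})$ when $d$ is large enough.

Total variation error $1/n$ changes each expectation by at most two, and changing one spin changes the sum by at most two. So every update must change $\Omega(n^{1/2-\alpha})$ spins in expectation. This proves Proposition 3.5. ∎

## 9 Conclusion

Spatial mixing is not necessary for dynamic inference. Optimal entropy decay already gives a polynomial speedup for bounded-degree MRFs. The same reduction gives a fully dynamic uniform spanning tree on every connected graph.

Our guarantees are amortized and hold against a non-adaptive adversary. For MRFs, a gap remains between the exponents $1/2$ and $1-c$. For spanning trees we know of no polynomial lower bound. We leave open whether subpolynomial update time is possible, whether $m$ can be replaced by $n$, and whether the result extends to general weights and other matroids.
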